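\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,total={6in,8.6in}]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\m}{\mathfrak m}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\me}{m_\epsilon}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\wt}{wt}

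\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{suslinq}{Question $Q(n)$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title[Suslin's question on unimodular rows]{An answer to Suslin's question on unimodular rows over polynomial and graded rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a commutative, non-negatively graded ring in which $n!$ is invertible. We prove that every unimodular row of length $n+1$ over $A$ is carried to its component of degree zero by a matrix of determinant one. For $A=R[t]$ this answers a question of Suslin. It removes all dimension hypotheses from the completion theorems of Roitman, Rao and Garg--Gupta. We show that the hypothesis on $n!$ is necessary. As an application, the Bass--Quillen conjecture holds for every regular local ring whose residue characteristic exceeds its dimension.
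\end{abstract}
\maketitle

\noindent{\it Mathematics Subject Classification: 13A02, 13C10, 14F42, 19A13, 19B14}

\noindent{\it Keywords: Unimodular rows, Graded rings, Henselian pairs, Rigidity, Bass--Quillen conjecture}

\section{Introduction}

A row $\bv=(v_0,\dots,v_n)$ over a commutative ring $R$ is \emph{unimodular} if its entries generate $R$. It is \emph{completable} if it is the first row of an invertible matrix, that is, if the stably free module $\ker(\bv\colon R^{n+1}\to R)$ is free. One would like to know whether passing from $R$ to $R[t]$ can create new rows that are not completable. In 1977 Suslin \cite[\S5]{Su1} raised the following question, which we label as in \cite{GG}.

\begin{suslinq}
Suppose that $n!$ is invertible in $R$. Can every unimodular row $\bv(t)$ of length $n+1$ over $R[t]$ be carried to $\bv(0)$ by an element of $\SL_{n+1}(R[t])$?
\end{suslinq}

Let $R$ be Noetherian of dimension $d$. The answer was known to be positive for $n\ge d+1$ (Suslin \cite{Su2}), for $n\ge d/2+1$ in positive characteristic (Roitman \cite{Ro}), and for $n=d$ or $(n,d)=(2,3)$ (Rao \cite{Ra1,Ra2}). It was also known for unramified regular rings (Lindel \cite{Lin}, Popescu \cite{Po}). As far as we know, the general case was open for every $n\ge2$, even for $\Q$-algebras.

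Garg and Gupta \cite[Theorem A]{GG} recently extended Rao's theorem to graded rings. They showed that if $R$ is local and $d!$ is invertible, then rows of length $d+1$ are completable over any graded $R$-subalgebra of $R[t]$. They observed that such a statement would follow from $Q(d)$, and they asked for analogues in several variables, for monoid algebras and for determinantal rings. Rows of length $\dim A+1$ over certain graded domains $A$ had been treated by Banerjee \cite{Ban}. Our main theorem allows any graded ring and assumes no relation between the length of the row and the dimension.

\begin{mainthm}[see Theorem \ref{main}]\label{A}
Let $A=\bigoplus_{i\ge0}A_i$ be a graded ring in which $n!$ is invertible. Every unimodular row of length $n+1$ over $A$ is carried to its component of degree zero by an element of $\SL_{n+1}(A)$. In particular, it is completable if $A_0$ is local, and $Q(n)$ has a positive answer for all $n$ and all $R$.
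\end{mainthm}

This settles the three questions of Garg and Gupta just mentioned (Corollary \ref{corGG}). It also proves the Bass--Quillen conjecture for regular local rings of dimension $d$ in which $d!$ is invertible (Corollary \ref{corBQ}). For general ramified regular local rings that conjecture was known for $d\le2$, and for $d=3$ with $6$ invertible \cite{Ra1}. A recent preprint of Li \cite{Li} treats $d=3$ in all residue characteristics, for one variable.

Write $\bv^{(m)}=(v_0^m,v_1,\dots,v_n)$. Suslin proved that $\bv^{(n!)}$ is always completable. As in \cite{Ra1} and \cite{GG}, the completion theorem therefore comes from a divisibility theorem for elementary orbits. Ours needs no group structure on the orbit space.

\begin{mainthm}[see Theorem \ref{divisible}]\label{B}
Let $n\ge2$ and let $2m$ be invertible in $R$. Every unimodular row $\bv(t)$ of length $n+1$ over $R[t]$ with $\bv(0)=(1,0,\dots,0)$ is elementarily equivalent to a row of the form $\bw^{(m)}$.
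\end{mainthm}

The one remaining hypothesis in Theorem \ref{A} cannot be weakened.

\begin{mainthm}[see Theorem \ref{sharp}]\label{C}
Let $k$ be a field of characteristic $p$, with $0<p\le n$. There are a Noetherian local $k$-algebra $R$ of dimension $2n$ and a unimodular row of length $n+1$ over $R[t]$ that is not completable. For even $n$ there is also an example of characteristic $2$ with $\dim R=n$.
\end{mainthm}

Thus the conclusion of $Q(n)$ holds for all algebras over a ring $\Lambda$ if and only if $n!$ is a unit of $\Lambda$. The second example shows that the hypothesis on $d!$ cannot be dropped even from the theorems of Rao and Garg--Gupta. The Hermite ring conjecture (see \cite{Lam}) predicts that stably free $R[t]$-modules are free when $R$ is local. By Theorems \ref{A} and \ref{C}, it is true for $\Q$-algebras and false in every prime characteristic.

We now describe the proof of Theorem \ref{B}. We may assume that $m$ is even and that $R=P/I$, where $P$ is a polynomial ring over $\Z[1/m]$. Let $S$ and $T$ be the henselizations of $P$ and $P[t]$ along $I$. The row lifts to $T$, which is a filtered colimit of smooth algebras, so motivic homotopy theory applies. The price is that $T$ is not a polynomial ring over $S$. The key point, Proposition \ref{rigidity}, is that it behaves like one for cohomology theories with $m$-torsion coefficients. Over a field, this kills all the obstructions to lifting a row through the map $\bw\mapsto\bw^{(m)}$. In characteristic zero it also makes the lift unique up to homotopy, and uniqueness lets us glue the lift in characteristic zero to the lifts in positive characteristic.

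Several ideas are borrowed. The use of divisibility in a relative Picard group is the rigidity argument of Suslin \cite{Su4}, Gabber \cite{Ga1}, Gillet--Thomason \cite{GT} and Suslin--Voevodsky \cite{SV}. The transfers are Voevodsky's framed transfers \cite{GP}, which Ananyevskiy and Druzhinin \cite{AD} used to prove rigidity over henselian local rings. Studying a singular ring through henselizations of smooth ones is familiar from the theorem of Bhatt and Lurie in \cite[Appendix A]{EHKSY}. Motivic spheres with an integer inverted were studied, in connection with Suslin's theorem, by Asok, Fasel and Hopkins \cite{AFH}. Our passage from unstable to stable homotopy theory rests on a theorem of Bachmann \cite{Ba}, which builds on \cite{BY}.

Section 2 collects the results that we quote. Section 3 proves the rigidity statement, and Section 4 applies it over a prime field. Section 5 contains the main theorems, the examples and two questions.

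{\bf All rings are commutative with $1$, and gradings are indexed by the non-negative integers. Rows of length at most $2$ are always completable, so we assume that $n\ge2$.}

\section{Preliminaries}

\subsection{Unimodular rows}
Let $J$ be an ideal of a ring $B$. We write $\Um_{n+1}(B,J)$ for the set of unimodular rows congruent to $e_1=(1,0,\dots,0)$ modulo $J$, and $\SL_{n+1}(B,J)$ for the congruence subgroup. The group $\E_{n+1}(B,J)$ is the normal subgroup of the elementary group $\E_{n+1}(B)$ generated by the matrices $e_{ij}(a)$ with $a\in J$. If $B\to B/J$ has a ring section, then
\begin{equation}\label{split}
\E_{n+1}(B,J)=\E_{n+1}(B)\cap\SL_{n+1}(B,J)
\end{equation}
by \cite[p.~204, Lemma 1.5]{Lam}. We need the local-global principle of Quillen and Vaserstein in a relative form. The proof is the usual one.

\begin{lemma}\label{patch}
Let $\bv(\lambda)\in\Um_{n+1}(B[\lambda])$. Suppose that $\bv(\lambda)\in\bv(0)\SL_{n+1}(B_\m[\lambda],J_\m[\lambda])$ for every maximal ideal $\m$ of $B$. Then $\bv(\lambda)=\bv(0)\gamma(\lambda)$ for some $\gamma\in\SL_{n+1}(B[\lambda],J[\lambda])$ with $\gamma(0)=1$.
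\end{lemma}

\begin{proof}
The elements $a\in B$ with $\bv(\lambda+a\lambda')\in\bv(\lambda)\SL_{n+1}(B[\lambda,\lambda'],J[\lambda,\lambda'])$ form an ideal. Given $\m$, there is $a\notin\m$ such that $\bv(\lambda)=\bv(0)\delta(\lambda)$ with $\delta\in\SL_{n+1}(B_a[\lambda],J_a[\lambda])$. The matrix $\delta(\lambda)^{-1}\delta(\lambda+\lambda')$ carries $\bv(\lambda)$ to $\bv(\lambda+\lambda')$. It has the form $1+\lambda'\delta'$, where $\delta'$ has entries in $J_a[\lambda,\lambda']$. Replacing $\lambda'$ by $a^N\lambda'$ with $N$ large clears the denominators and makes the required identities hold over $B$. So the ideal contains $a^N$, and hence it is the unit ideal. Setting $\lambda=0$ gives a matrix $\gamma$, which we replace by $\gamma(0)^{-1}\gamma$.
\end{proof}

\subsection{Henselian pairs}
We use the following standard facts \cite{Stacks}. Henselization along an ideal is a filtered colimit of \'etale algebras. It commutes with quotients and preserves the Noetherian property. For ideals $K\subset I$, the pair $(B,I)$ is henselian if and only if $(B,K)$ and $(B/K,I/K)$ are.

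If $(B,I)$ is henselian, then $I$ lies in the Jacobson radical, and every $B/I$-point of a smooth affine $B$-scheme lifts to $B$ \cite{El}. Moreover, a torsion \'etale sheaf on $\Spec B$ has the same cohomology as its restriction to $\Spec B/I$ \cite{Ga2}.

\begin{lemma}\label{hensel}
Let $(B,K)$ be a henselian pair. If $\bv,\bv'\in\Um_{n+1}(B)$ are congruent modulo $K$, then $\bv'\in\bv\E_{n+1}(B,K)$.
\end{lemma}

\begin{proof}
Let $N_1,\dots,N_s$ be the matrix units $E_{ij}$, $i\ne j$, together with their conjugates $e_{ji}(1)E_{ij}e_{ji}(-1)$. They span the matrices of trace zero. Hence the rows $\bv N_l$ span $B^{n+1}$, as one checks over the residue fields. Consider the equation $\bv\prod_l(1+c_lN_l)=\bv'$ in the unknowns $c_l$. Modulo $K$ it has the solution $c=0$, at which the Jacobian is surjective. This solution therefore lifts to one with all $c_l\in K$.
\end{proof}

\subsection{The space of unimodular rows}
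Call a ring \emph{ind-smooth} if it is a filtered colimit of smooth algebras over $\Z$ or over some $\F_p$. Let $B[\Delta^\bullet]$ be the usual simplicial ring of polynomial functions on algebraic simplices. Put $\cU(B)=\Um_{n+1}(B[\Delta^\bullet])$, a simplicial set with base point $e_1$. We quote three results.

\begin{itemize}
\item[(U1)] If $B$ is ind-smooth, then finitely generated projective $B[\lambda]$-modules are extended from $B$ (\cite{Lin,Po}, see \cite[Theorem 5.2.1]{AHW1}). Hence every $\bv(\lambda)\in\Um_{n+1}(B[\lambda])$ lies in $\bv(0)\SL_{n+1}(B[\lambda])$.
\item[(U2)] If $B$ is ind-smooth, then every $\gamma\in\SL_{n+1}(B[\lambda])$ with $\gamma(0)=1$ is elementary. This is due to Vorst over a field and to Stavrova \cite{St} over $\Z$.
\item[(U3)] On smooth algebras over $\Z$ or over a field, $\cU$ is weakly equivalent to the motivic localization of $\A^{n+1}\setminus0$ \cite[Corollary 4.2.6]{AHW2}. In particular, it sends Nisnevich squares of such algebras to homotopy cartesian squares.
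\end{itemize}

A \emph{split pair} consists of ind-smooth rings $S\to T\to S$ whose composite is the identity. For such a pair put
\[
J=\ker(T\to S),\qquad \cN(T)=\Um_{n+1}(T[\Delta^\bullet],J[\Delta^\bullet]).
\]
The ring $S$ will always be clear from the context.

\begin{lemma}\label{fibre}
For a split pair, $\cN(T)$ is the homotopy fibre of $\cU(T)\to\cU(S)$ over $e_1$, and
\[
\pi_0\cN(T)=\Um_{n+1}(T,J)/\E_{n+1}(T,J).
\]
\end{lemma}

\begin{proof}
By (U1), a $j$-simplex in the base component of $\cU(S)$ has the form $e_1\gamma$ with $\gamma\in\SL_{n+1}(S[\Delta^j])$. Multiplication by $\gamma$ identifies the pullback of $\cU(T)$ to this simplex with $\Delta^j\times\cN(T)$. So the map is a simplicial fibre bundle over the base component, and the first assertion follows.

Rows in one $\E_{n+1}(T,J)$-orbit are clearly joined by a path. Conversely, let $\bv(\lambda)\in\Um_{n+1}(T[\lambda],J[\lambda])$. We check the hypothesis of Lemma \ref{patch} at a maximal ideal $\m$ of $T$. If $J\not\subset\m$, it holds by (U1). If $J\subset\m$, then $T_\m\to T_\m/J_\m$ has a ring section. By (U1) we can write $\bv(\lambda)=e_1\delta$ with $\delta\in\SL_{n+1}(T_\m[\lambda])$. The reduction $\bar\delta$ modulo $J$ fixes $e_1$. Replacing $\delta$ by $\bar\delta^{-1}\delta$, we may assume that $\delta\equiv1$ modulo $J$. Then $\bv(\lambda)=\bv(0)\delta(0)^{-1}\delta(\lambda)$, as required. Lemma \ref{patch} now gives a matrix $\gamma$, and $\gamma(1)\in\E_{n+1}(T,J)$ by (U2) and \eqref{split}.
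\end{proof}

\subsection{Motivic spectra}\label{motivic}
Let $k$ be a perfect field of characteristic different from $2$. Sheaves and their cohomology are taken in the Nisnevich topology on smooth $k$-schemes. Let $\SH(k)$ and $\SH^{S^1}(k)$ be the motivic categories of $\PP^1$-spectra and $S^1$-spectra, and let $\omega^\infty\colon\SH(k)\to\SH^{S^1}(k)$ be the forgetful functor. Put $\TT=\A^1/\Gm$. For a spectrum $E$ write $E^c(Y)=[\Sigma^\infty Y_+,\Sigma^cE]$. All functors are extended to filtered colimits of smooth $k$-algebras by taking colimits. The following facts are due to Morel \cite{Mo}.

\begin{itemize}
\item[(M1)] The sphere spectrum and the spaces $\TT^{\wedge r}$, $r\ge2$, have endomorphism ring $\GW(k)$. For even $m$, the map $x\mapsto x^m$ of $\Gm$ has stable class $\me=\frac m2h$, where $h=\langle1,-1\rangle$. If $-1$ is a square, then $\me=m$.
\item[(M2)] The motivic localization $\cX$ of $\A^{n+1}\setminus0$ is $(n-1)$-connected. Its homotopy sheaves are strictly $\A^1$-invariant, and $\pi_n\cX=\mathbf K^{MW}_{n+1}$. Strictly $\A^1$-invariant sheaves are closed under kernels, cokernels, extensions and filtered colimits.
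\item[(M3)] For an $S^1$-spectrum $E$, the sheaf $\pi_i\Omega^q_{\Gm}E$ is the $q$-fold contraction $(\pi_iE)_{-q}$. If $M$ is strictly $\A^1$-invariant and $M_{-q}=0$, then $H^c(Y,M)=0$ for all smooth $Y$ and all $c\ge q$, by the Gersten resolution.
\end{itemize}

A spectrum is \emph{$q$-effective} if it lies in the localizing subcategory generated by the objects $\Gm^{\wedge q}\wedge Y_+$. The $q$-effective cover $f_qE\to E$ of an $S^1$-spectrum becomes an equivalence after applying $\Omega^q_{\Gm}$. A $q$-effective $S^1$-spectrum killed by $\Omega^q_{\Gm}$ is zero.

\begin{theorem}[Bachmann]\label{bachmann}
Put $q=2$ if $k$ has characteristic zero, and $q=3$ otherwise. Let $M$ be a strictly $\A^1$-invariant sheaf, with Eilenberg--Mac Lane $S^1$-spectrum $HM$. Then $f_qHM$ is connective, and $f_qHM\simeq\omega^\infty E$ for some $E\in\SH(k)$.
\end{theorem}

Indeed, $f_qHM$ lies in the heart of the category of $q$-effective $S^1$-spectra \cite[\S6]{BY}, so it is connective. The functor $\omega^\infty$ preserves $q$-effective objects \cite{Le,BE}. Bachmann \cite[\S1.3 and \S4]{Ba} proves that, for these $q$, it induces an equivalence between the hearts of the two $q$-effective categories.

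\section{Preparatory results}

In this section and the next, $m$ is a positive even integer. The first lemma says that two sections of a curve which is an affine line modulo $I$ differ, up to homotopy, by $m$-th powers.

\begin{lemma}\label{curve}
Let $(S,I)$ be a Noetherian henselian pair with $m\in S^\times$. Let $B$ be an \'etale $S[t]$-algebra with $B/IB=(S/I)[t]$, and let $\sigma_0,\sigma_1$ be sections of $U=\Spec B$ over $S$, with images $\Sigma_0,\Sigma_1$. After inverting an element of $1+IB$, each $\Sigma_i$ is defined by one equation $\ell_i$, and there are $f_0,f_1\in B$ with the following properties.
\begin{enumerate}
\item[(a)] The ring $B[\lambda]/((1-\lambda)f_0+\lambda f_1)$ is finite over $S[\lambda]$.
\item[(b)] On an open neighbourhood of $V(f_i)\cup\Sigma_i$ we have $f_i=u_i\ell_ig_i^m$, where $u_i$ is a unit and $g_i$ is a regular function.
\end{enumerate}
\end{lemma}

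\begin{proof}
Put $U_0=V(IB)=\A^1_{S/I}$. Every open neighbourhood of $U_0$ contains one of the form $\Spec B_b$ with $b\in1+IB$. It also contains every closed subscheme of $U$ that is finite over $S$, since the closed points of such a subscheme lie over $V(I)$. So we may shrink $U$ freely around $U_0$.

Let $\ell_i=t-\sigma_i^*(t)$. Then $V(\ell_i)$ is \'etale over $S$, so it is the disjoint union of $\Sigma_i$ and a closed subscheme that misses $U_0$. After shrinking, $V(\ell_i)=\Sigma_i$.

\smallskip\noindent{\bf Step 1: a compactification.}
By Zariski's main theorem, $U$ is open in a scheme $\overline U$ finite over $\PP^1_S$. The section $\Sigma_0$ is an effective Cartier divisor on $\overline U$. Since it is affine, the maps
\[
H^1(\overline U,\cO((r-1)\Sigma_0))\longrightarrow H^1(\overline U,\cO(r\Sigma_0))
\]
are surjective. These are finitely generated $S$-modules, so the maps are bijective for large $r$. For such $r$, a generator of the trivial bundle $\cO(r\Sigma_0)|_{\Sigma_0}$ lifts to a global section. Together with the canonical section, it defines a morphism $\varphi\colon\overline U\to\PP^1_S$ with $\varphi^{-1}(\infty)=r\Sigma_0$.

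Let $\overline U\to C\to\PP^1_S$ be the Stein factorization of $\varphi$. Each fibre of $U_0$ over $\Spec S/I$ is an affine line on which $\varphi$ is not constant. So $U_0$ lies in the open set where $\varphi$ is quasi-finite, and on that set $\overline U\to C$ is an open immersion. After shrinking, we have an open immersion $j\colon U\to C$. As $C$ is finite over $\PP^1_S$, the divisor $\Sigma_0$ is ample on $C$ and has affine complement. Let $C_\infty=C\setminus U$, with its reduced structure.

\smallskip\noindent{\bf Step 2: divisibility.}
Let $\Pic(C,C_\infty)$ be the group of line bundles on $C$ with a trivialization on $C_\infty$. It equals $H^1_{\text{\'et}}(C,G)$, where $G$ is the sheaf of units that restrict to $1$ on $C_\infty$. The Kummer sequence $1\to j_!\mu_m\to G\to G\to1$ gives an injection
\[
\Pic(C,C_\infty)/m\longrightarrow H^2_{\text{\'et}}(C,j_!\mu_m)=H^2_{\text{\'et}}(\Spec S,R\pi_!\mu_m),
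\]
where $\pi\colon U\to\Spec S$ is the projection. By Gabber's theorem, the last group does not change on restriction to $\Spec S/I$. There $U$ becomes the affine line, so $R\pi_!\mu_m$ becomes $\Z/m[-2]$ by proper base change. The group is therefore $H^0(\Spec S/I,\Z/m)$, and the class of $\Sigma_1-\Sigma_0$ is its degree on the geometric fibres, which is zero.

Hence there are a line bundle $L$ on $C$, a trivialization $\tau$ of $L|_{C_\infty}$, and an isomorphism $L^m\cong\cO(\Sigma_1-\Sigma_0)$ taking $\tau^m$ to the canonical trivialization.

\smallskip\noindent{\bf Step 3: the functions.}
Let $s_i$ be the canonical section of $\cO(\Sigma_i)$. By Serre vanishing, for large $N$ the section $\tau s_0^N$ on $C_\infty$ extends to a section $a$ of $L(N\Sigma_0)$. Then $F_0=s_0a^m$ and $F_1=s_1s_0^{mN}$ are sections of $\cO(\Sigma_1+mN\Sigma_0)$. They agree on $C_\infty$ and have no zero there. So the zero scheme of $(1-\lambda)F_0+\lambda F_1$ is proper over $S[\lambda]$ and is closed in the affine scheme $U\times\A^1$. It is therefore finite. Divide $F_i$ by the generator $(s_1/\ell_1)(s_0/\ell_0)^{mN}$ on $U$ to obtain $f_i\in B$. Then (a) holds, and $f_1=\ell_1\ell_0^{mN}$ satisfies (b).

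The zero scheme of $a$ is closed in $V(f_0)$, so it is finite over $S$. Its intersection with $U_0=\A^1_{S/I}$ is thus a relative effective Cartier divisor, finite and flat over $S/I$. Such a divisor is principal, being defined by the characteristic polynomial of $t$. So $L(N\Sigma_0)$ is trivial on $U_0$. A generator lifts to a section on $U$, which generates on a neighbourhood of $U_0$. On that neighbourhood, write $a$ as $g_0$ times this generator. This gives (b) for $f_0$.
\end{proof}

The next lemma turns this homotopy into a relation in cohomology. We construct by hand the framed transfers that it needs.

\begin{lemma}\label{transfer}
Let $k$ be as in \S\ref{motivic}, let $Y$ be a smooth affine $k$-scheme, and let $U$ be affine and \'etale over $\A^1_Y$. Let $\sigma_0,\sigma_1$ be sections of $\pi\colon U\to Y$, with images $\Sigma_i=V(\ell_i)$. Suppose that $f_0,f_1\in\cO(U)$ satisfy {\rm(a)} and {\rm(b)} of Lemma \ref{curve}, with $\cO(Y)$ in place of $S$. If $E\in\SH(k)$ and $\alpha\in E^c(U)$ satisfies $\sigma_0^*\alpha=0$, then $\sigma_1^*\alpha\in\me E^c(Y)$.
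\end{lemma}

\begin{proof}
Since $U$ has trivial tangent bundle over $Y$, we can fix a closed embedding $U\subset\A^r_Y$ and a trivialization of its normal bundle. Let $Z\subset U$ be closed and finite over $Y$. Then $Z$ is closed in $(\PP^1)^r_Y$. Collapsing its complement and applying homotopy purity gives a map
\[
Y_+\wedge(\PP^1)^{\wedge r}\longrightarrow\A^r_Y/(\A^r_Y\setminus Z)\simeq\TT^{\wedge(r-1)}\wedge U/(U\setminus Z).
\]
So we have a stable map $\delta_Z\colon\TT\wedge Y_+\to U/(U\setminus Z)$. Purity is natural for transversal maps of smooth closed pairs \cite[\S3.5]{Ho}. Hence $\delta_Z$ is compatible with enlarging $Z$ and with base change in $Y$. It is an isomorphism when $Z$ is the image of a section.

Let $f$ be a function on an open neighbourhood $W$ of $Z$, invertible outside $Z$. The map $(f,\mathrm{incl})\colon W\to\A^1\times U$ induces
\[
\theta(f)\colon U/(U\setminus Z)\simeq W/(W\setminus Z)\longrightarrow\TT\wedge U_+.
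\]
Desuspending $\theta(f)\delta_Z$ gives a map $\rho(f)\colon\Sigma^\infty Y_+\to\Sigma^\infty U_+$ in $\SH(k)$. It does not change if we shrink $W$ or enlarge $Z$ within $W$. We make three observations.

First, $\rho(f_0)=\rho(f_1)$. Indeed, by (a) the construction applies to $(1-\lambda)f_0+\lambda f_1$ over $Y\times\A^1$.

Second, $\rho(f_i)\equiv\rho(u_i\ell_i)$ modulo $\me$. To see this, take $Z=V(f_i)$. Both $\theta(f_i)$ and $\theta(u_i\ell_i)$ factor through the map
\[
(u_i\ell_i,\,g_i,\,\mathrm{incl})\colon W/(W\setminus Z)\longrightarrow(\A^2/\Gm^2)\wedge U_+ .
\]
So it suffices to compare the maps $\A^2/\Gm^2\to\TT$ given by $xy^m$ and by $x$. They are the suspensions of the corresponding pointed maps $\Gm^2\to\Gm$. Stably, $\Gm^2$ splits as $\Gm\vee\Gm\vee(\Gm\wedge\Gm)$. In this splitting the map $(x,y)\mapsto(x,y^m)$ is $1\vee\me\vee\me$, and the map $(x,y)\mapsto(x,1)$ is $1\vee0\vee0$. Composing with the multiplication of $\Gm$ proves the congruence.

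Third, $\rho(u_i\ell_i)=\sigma_i\circ a_i$ for an automorphism $a_i$ of $\Sigma^\infty Y_+$. Here we may take $Z=\Sigma_i$, so that $\delta_Z$ is an isomorphism. The function $u_i\ell_i$ trivializes the normal bundle of $\Sigma_i$, and so identifies $W/(W\setminus\Sigma_i)$ with $\TT\wedge Y_+$. By naturality of purity, $\theta(u_i\ell_i)$ then becomes $\TT\wedge\sigma_i$.

Together these give $a_1^*\sigma_1^*\alpha\equiv a_0^*\sigma_0^*\alpha=0$ modulo $\me E^c(Y)$. Since $a_1^*$ is a $\GW(k)$-linear automorphism, the lemma follows.
\end{proof}

\begin{notation}\label{setup}
Let $P=\Z[1/m][X_1,\dots,X_r]$ and let $I$ be any ideal of $P$. Let $S$ and $T$ be the henselizations of $P$ along $I$ and of $P[t]$ along $IP[t]$. Setting $t=0$ makes them a split pair. For a field $k$ in which $m$ is invertible, put $S_k=S\otimes_\Z k$ and $T_k=T\otimes_\Z k$. These are filtered colimits of smooth $k$-algebras of dimension at most $r+1$. If $F$ is a functor to abelian groups, $NF(T_k)$ denotes the kernel of $F(T_k)\to F(S_k)$. It is a natural direct summand of $F(T_k)$. If $F$ takes values in pointed spaces, $NF(T_k)$ denotes the homotopy fibre.
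\end{notation}

\begin{proposition}\label{rigidity}
Let $k$ be a perfect field in which $m$ is invertible, and let $E\in\SH(k)$. Then $\me$ acts bijectively on $NE^c(T_k)$ for every $c$.
\end{proposition}

\begin{proof}
Let $\alpha\in NE^c(T_k)$. The ring $T$ is the filtered colimit of the \'etale $S[t]$-algebras $B$ with $B/IB=(S/I)[t]$. So $\alpha$ comes from a class $\beta\in E^c(B\otimes k)$ for one such $B$.

Put $B'=B\otimes_ST$. This is \'etale over a polynomial ring $T[t']$, and $B'/IB'=(T/IT)[t']$. The map $B\to T$ defines a section $\sigma_1$ of $\Spec B'$ over $T$. The composite $B\to T\to S\to T$ defines a second section $\sigma_0$. The image $\beta'\in E^c(B'\otimes k)$ of $\beta$ satisfies $\sigma_1^*\beta'=\alpha$ and $\sigma_0^*\beta'=0$.

Apply Lemma \ref{curve} to $B'$ over the henselian pair $(T,IT)$, and tensor the result with $k$. All the data are finitely presented. Together with $\beta'$ and the equation $\sigma_0^*\beta'=0$, they descend from $T_k$ to a smooth $k$-algebra. Lemma \ref{transfer} gives $\alpha\in\me E^c(T_k)$. Projecting to the summand $NE^c(T_k)$ shows that $\me$ acts surjectively on it.

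Now apply this to the cone $E/\me$. The groups $N(E/\me)^c(T_k)$ are divisible by $\me$ and killed by $\me^2$, so they vanish. The long exact sequence gives bijectivity.
\end{proof}

\section{Lifting rows over a prime field}

We keep Notation \ref{setup}. In this section $k$ is $\Q$, or $\F_p$ with $p\nmid m$. We put $k'=k(\sqrt{-1})$, and $q$ is as in Theorem \ref{bachmann}. Call a strictly $\A^1$-invariant sheaf $M$ \emph{negligible} if $M[1/m]$ vanishes on smooth $k'$-schemes.

\begin{lemma}\label{vanish}
If $M$ is negligible, then $NH^c(T_k,M)=0$ for $c\ge q$. If in addition $HM\simeq\omega^\infty E$ for some $E\in\SH(k)$, then this holds for all $c$.
\end{lemma}

\begin{proof}
Suppose first that $E\in\SH(k)$ satisfies $E^c(Y)[1/m]=0$ for all smooth $k'$-schemes $Y$. We claim that $NE^c(T_k)=0$. Over $k'$ we have $\me=m$, so $NE^c(T_{k'})=0$ by Proposition \ref{rigidity}. If $k'\ne k$, consider the map $\PP^1\to\PP^1/(\PP^1\setminus0)\simeq\TT$ defined by $x^2+1$. It is homotopic to the map defined by $x^2$, so its class is $h$. It factors through
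\[
\PP^1/(\PP^1\setminus\Spec k')\simeq\TT\wedge(\Spec k')_+ .
\]
So multiplication by $h$ on $NE^c(T_k)$ factors through $NE^c(T_{k'})=0$. But $\me=\frac m2h$ acts bijectively. This proves the claim, and with it the second assertion.

For the first assertion, choose $E$ with $\omega^\infty E\simeq f_qHM$ by Theorem \ref{bachmann}. The base change of $(f_qHM)[1/m]$ to $k'$ is $q$-effective and is killed by $\Omega^q_{\Gm}$, so it is zero. By the claim, $NE^c(T_k)=0$ for all $c$.

The cofibre $K$ of $f_qHM\to HM$ is connective, and $(\pi_iK)_{-q}=0$ for all $i$. By (M3), $H^{c+i}(Y,\pi_iK)=0$ for $c\ge q$ and $i\ge0$. The descent spectral sequence gives $K^c(Y)=0$ for $c\ge q$. So $E^c(Y)\to H^c(Y,M)$ is surjective in this range, and hence so is $NE^c(T_k)\to NH^c(T_k,M)$.
\end{proof}

Let $\psi$ denote the map $\bw\mapsto\bw^{(m)}$. It fixes $e_1$, so it acts on the pointed spaces $\cX$, $\cU$ and $\cN$. Let $M_j$, $j\ge1$, be the homotopy sheaves of the homotopy fibre of $\psi\colon\cX\to\cX$. By (M2), this fibre is connected, and the $M_j$ are abelian and strictly $\A^1$-invariant. The following lemma is an instance of the localization theory of \cite{AFH}.

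\begin{lemma}\label{torsion}
Every $M_j$ is negligible. Moreover, $HM_1\simeq\omega^\infty E$ for some $E\in\SH(k)$.
\end{lemma}

\begin{proof}
We have $\Sigma\cX\simeq\TT^{\wedge(n+1)}$, and $\Sigma\psi$ has class $\me$. So $M_1$ is zero for $n\ge3$, and is $\mathbf K^{MW}_3/\me$ for $n=2$. The latter is a term of the homotopy module $\mathbf K^{MW}_*/\me$, which proves the second assertion.

Now work over $k'$. By (M1), $\psi^*$ is multiplication by $m$ on $\widetilde H^*(\cX,L)$ for every strictly $\A^1$-invariant sheaf $L$. Let $\cX[1/m]$ be the stalkwise localization of the simply connected sheaf $\cX$. Its homotopy sheaves are the $(\pi_i\cX)[1/m]$, and it has the same cohomology as $\cX$ with coefficients in sheaves of $\Z[1/m]$-modules.

Suppose that $L=M_j[1/m]$ is nonzero, with $j$ minimal. By the relative Hurewicz theorem, the first nonzero reduced homology sheaf of the cone of $\psi[1/m]$ is $L$, in degree $j+1$. So the cone has nonzero reduced cohomology with coefficients in $L$. This is impossible, since $\psi^*=m$ is bijective on $\widetilde H^*(\cX,L)$.
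\end{proof}

\begin{proposition}\label{field}
Every homotopy fibre of $\psi\colon\cN(T_k)\to\cN(T_k)$ is nonempty. If $k=\Q$, every homotopy fibre is also connected.
\end{proposition}

\begin{proof}
By (U3) and Lemma \ref{fibre}, $\cN(T_k)\simeq N\cX(T_k)$. Consider the Moore--Postnikov tower
\[
\cX\longrightarrow\cdots\longrightarrow\cY_2\longrightarrow\cY_1\longrightarrow\cY_0=\cX
\]
of $\psi$. Since $\cX$ is simply connected, $\cY_j$ is the homotopy fibre of a pointed map $\cY_{j-1}\to K(M_j,j+1)$. We obtain fibre sequences
\[
N\cY_j(T_k)\longrightarrow N\cY_{j-1}(T_k)\longrightarrow NK(M_j,j+1)(T_k).
\]
The last space has $\pi_0=NH^{j+1}(T_k,M_j)$ and $\pi_1=NH^j(T_k,M_j)$.

We apply Lemmas \ref{vanish} and \ref{torsion}. For $j=1$ both groups vanish. For $j\ge2$ the first group vanishes because $j+1\ge3\ge q$. If $k=\Q$, the second vanishes too, because $j\ge2=q$. So the homotopy fibres of $N\cY_j(T_k)\to N\cY_{j-1}(T_k)$ are nonempty, and they are connected if $k=\Q$. Both properties are preserved by composition.

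Finally, the smooth schemes involved have Nisnevich cohomological dimension at most $r+1$. Hence $N\cX(T_k)\to N\cY_j(T_k)$ has nonempty connected homotopy fibres for large $j$.
\end{proof}

\section{Main results}

We first glue the lifts obtained in the different characteristics.

\begin{theorem}\label{divisible}
Let $m\ge1$ and let $R$ be a ring in which $2m$ is invertible. For every $\bv\in\Um_{n+1}(R[t],(t))$ there is $\bw\in\Um_{n+1}(R[t],(t))$ with
\[
\bv\in\bw^{(m)}\E_{n+1}(R[t],(t)).
\]
\end{theorem}

\begin{proof}
Replacing $m$ by $2m$, we may assume that $m$ is even. We may also assume that $R$ is finitely generated over $\Z[1/m]$. Write $R=P/I$ as in Notation \ref{setup}, so that $T/IT=R[t]$. Lift $\bv$ to a row over $P[t]$ that is congruent to $e_1$ modulo $t$. Since $IT$ lies in the Jacobson radical of $T$, the lift belongs to $\Um_{n+1}(T,J)$. We call it $\bv$ again.

For a split pair $(S_1,T_1)$ receiving a map from $(S,T)$, let $\Phi(T_1)$ be the homotopy fibre of $\psi\colon\cN(T_1)\to\cN(T_1)$ over $\bv$. Put $J_1=\ker(T_1\to S_1)$. By Lemma \ref{fibre}, $\Phi(T_1)$ is nonempty if and only if we can solve
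\begin{equation}\label{solve}
\bv=\bw^{(m)}\varepsilon,\qquad \bw\in\Um_{n+1}(T_1,J_1),\quad\varepsilon\in\E_{n+1}(T_1,J_1).
\end{equation}
It suffices to show that $\Phi(T)\ne\emptyset$, for we can then reduce \eqref{solve} modulo $I$.

By Proposition \ref{field}, \eqref{solve} has a solution over $T_\Q$. So $\Phi(T[1/\nu])\ne\emptyset$ for some squarefree integer $\nu>1$ prime to $m$. Let $S'$ and $T'$ be the henselizations of $S$ and $T$ along $\nu$, and put $J'=\ker(T'\to S')$. The square formed by $T$, $T[1/\nu]$, $T'$ and $T'[1/\nu]$ is a filtered colimit of Nisnevich squares of smooth $\Z$-algebras. The same is true for $S$. By (U3) and Lemma \ref{fibre},
\begin{equation}\label{glue}
\Phi(T)\simeq\Phi(T[1/\nu])\times^h_{\Phi(T'[1/\nu])}\Phi(T').
\end{equation}

We show that $\Phi(T')$ is nonempty. We have $T'/\nu T'=\prod_{p\mid\nu}T_{\F_p}$, and over this ring \eqref{solve} has a solution by Proposition \ref{field}. Lift it to a row $\bw\equiv e_1$ modulo $J'$ and a matrix $\varepsilon\in\E_{n+1}(T',J')$. The row $\bw$ is unimodular, because $\nu$ lies in the Jacobson radical of $T'$. Now $\bv\equiv\bw^{(m)}\varepsilon$ modulo $\nu T'\cap J'$. Lemma \ref{hensel}, applied to this ideal, corrects $\varepsilon$ to give a solution over $T'$.

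We show that $\Phi(T'[1/\nu])$ is connected. The rings $S'$ and $T'$ are the henselizations of $P$ and $P[t]$ along $I+\nu P$, so they form a pair as in Notation \ref{setup}. Every prime number not dividing $\nu$ is a unit in $S'$. Hence $S'[1/\nu]=S'_\Q$ and $T'[1/\nu]=T'_\Q$, and Proposition \ref{field} applies.

Thus \eqref{glue} is a homotopy fibre product of two nonempty spaces over a connected one. It is therefore nonempty.
\end{proof}

\begin{theorem}\label{main}
Let $A=\bigoplus_{i\ge0}A_i$ be a graded ring in which $n!$ is invertible, and put $A_+=\bigoplus_{i\ge1}A_i$. Let $\bv\in\Um_{n+1}(A)$, and let $\bar\bv\in\Um_{n+1}(A_0)$ be its component of degree zero. Then $\bv\sigma=\bar\bv$ for some $\sigma\in\SL_{n+1}(A,A_+)$.
\end{theorem}

\begin{proof}
Suppose first that $A=R[t]$. By Lemma \ref{patch} we may assume that $R$ is local, and then that $\bv(0)=e_1$. Theorem \ref{divisible} with $m=n!$ shows that $\bv$ is elementarily equivalent to some $\bw^{(n!)}$. That row is the first row of a matrix of determinant one, by Suslin's theorem \cite[Theorem 2]{Su1}. This proves the case $A=R[t]$.

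In general, consider the Swan--Weibel homomorphism $A\to A[t]$, $\sum a_i\mapsto\sum a_it^i$. It sends $\bv$ to a row $\bv(t)$ with $\bv(1)=\bv$ and $\bv(0)=\bar\bv$. The first case, evaluated at $t=1$, gives $\tau\in\SL_{n+1}(A)$ with $\bv\tau=\bar\bv$. The degree zero component $\bar\tau$ fixes $\bar\bv$, so we can take $\sigma=\tau\bar\tau^{-1}$.
\end{proof}

\begin{remark}
Let $\mathfrak a\subset A_+$ be a homogeneous ideal. Theorem \ref{main}, applied to $A_0\oplus\mathfrak a$, gives $\Um_{n+1}(A,\mathfrak a)=e_1\SL_{n+1}(A,\mathfrak a)$. This contains the relative form of the main theorem of \cite{GG}. The Swan--Weibel homomorphism also transfers Theorem \ref{divisible} to graded rings. If $A_0$ is local and $2m$ is invertible, then every row in $\Um_{n+1}(A)$ is elementarily equivalent to some $\bw^{(m)}$.
\end{remark}

The next corollary answers the last three of the four questions that close \cite{GG}.

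\begin{corollary}\label{corGG}
Let $R$ be a local ring in which $n!$ is invertible. Then $\Um_{n+1}(A)=e_1\SL_{n+1}(A)$ in each of the following cases.
\begin{enumerate}
\item $A$ is a graded $R$-subalgebra of $R[t_1,\dots,t_s]$.
\item $A=R[M]$, where $M$ is a commutative cancellative monoid without nontrivial units.
\item $A$ is the quotient of $R[t_1,\dots,t_s]$ by a homogeneous ideal, for example a generic determinantal ring.
\end{enumerate}
\end{corollary}

\begin{proof}
Cases (1) and (3) are immediate from Theorem \ref{main}. In case (2) we may assume that $M$ is generated by finitely many nonzero elements. The convex hull of their images in $M^{\mathrm{gp}}\otimes\Q$ does not contain $0$, for otherwise one of them would be a unit. So some homomorphism $M\to\Z$ is positive on all of them. It defines a grading of $A$ with $A_0=R$.
\end{proof}

\begin{corollary}\label{corBQ}
Let $R$ be a local ring. Suppose that $R$ contains $\Q$, or that $R$ is Noetherian of dimension $d$ and $d!$ is invertible in $R$. Then every finitely generated stably free $R[t_1,\dots,t_s]$-module is free. If $R$ is also regular, then every finitely generated projective $R[t_1,\dots,t_s]$-module is free.
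\end{corollary}

\begin{proof}
Rows of length $n+1$ over $R[t_1,\dots,t_s]$ are completable by Theorem \ref{main} if $R\supset\Q$ or $n\le d$. They are completable by \cite[Theorem 2.6]{Su2} if $n\ge d+1$. So all unimodular rows are completable, and free summands can be cancelled one at a time. If $R$ is regular, then $K_0(R[t_1,\dots,t_s])=K_0(R)=\Z$, so all finitely generated projective modules are stably free.
\end{proof}

By Quillen's patching theorem, it follows that stably extended projective modules over $R[t_1,\dots,t_s]$ are extended, for every ring $R$ whose local rings are as in the corollary.

\subsection{Necessity of the hypothesis}

\begin{theorem}\label{sharp}
Let $A$ be one of the following graded rings.
\begin{enumerate}
\item $A=k[z,x_1,\dots,x_n,y_1,\dots,y_n]/(z^2-\sum x_iy_i)$, where $k$ is a field of characteristic $p$ with $0<p\le n$.
\item $A=k[z,x_1,\dots,x_n]/(z^2-\sum a_ix_i^2)$, where $n$ is even and $k=\F_2(a_1,\dots,a_n)$ is a rational function field.
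\end{enumerate}
Then the unimodular row $(1+z,x_1,\dots,x_n)$ is not completable over $A$. Consequently, there is a maximal ideal $\m$ of $A$ such that $(1+tz,x_1,\dots,x_n)$ is not completable over $A_\m[t]$. The ring $A_\m$ has dimension $2n$ in case {\rm(1)} and dimension $n$ in case {\rm(2)}.
\end{theorem}

The rows are unimodular because $z^2\in(x_1,\dots,x_n)$. The assertion about $A_\m[t]$ follows from the assertion about $A$ by Lemma \ref{patch}, on setting $t=1$. We prove the assertion about $A$ in each case. The first proof uses the invariant $\wt$ introduced by Suslin in \cite[\S2]{Su3}.

\begin{proof}[Proof in case {\rm(1)}]
{\bf Step 1: the group $K_1(A)$.}
For $0\le j\le n$, let $D_j$ be the ring defined like $A$ with $j$ in place of $n$. Put $\overline K_1(D_j)=K_1(D_j)/k^\times$. For $j\ge1$ we can write $D_{j-1}=B/(f)$ and $D_j=B[x,y]/(xy-f)$, where $B$ is a polynomial ring over $k$.

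Let $V$ be the blow-up of $\Spec B[x]$ along the regular sequence $(x,f)$, with exceptional divisor $G$. Its two charts are $\Spec D_j$ and $\Spec B[w]$, where $x=fw$. The complement of the first chart is $H=\{w=0\}\cong\Spec B$, which lies in the regular locus. Localization and d\'evissage give an exact sequence
\[
K_1(B)\to K_1(V)\to K_1(D_j)\to K_0(B)\to K_0(V).
\]
By Thomason's blow-up formula \cite{Th}, $K_i(V)=K_i(B[x])\oplus K_i(D_{j-1})$. The second summand is embedded by pulling back to $G$, twisting by $\cO(-1)$ and pushing forward.

Since $\operatorname{div}(x)=H+G$, we have $[\cO_H]=1-[\cO(G)]=-[\cO_G(-1)]$. So the map $K_i(B)\to K_i(V)$ is $b\mapsto(0,-b|_{D_{j-1}})$. It is injective, since $K_i(B)=K_i(k)$ and $D_{j-1}$ has a $k$-point. Hence $\overline K_1(D_{j-1})\cong\overline K_1(D_j)$. The isomorphism is pullback to $D_j/(x)=D_{j-1}[y]$ followed by pushforward.

Now $\overline K_1(D_0)=1+kz$. For $c\in k$, let $\kappa(c)\in\overline K_1(A)$ be the class of multiplication by $1+cz$ on the module $A/(x_1,\dots,x_n)$, which has finite projective dimension. We have shown that $\kappa\colon(k,+)\to\overline K_1(A)$ is an isomorphism.

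\smallskip\noindent{\bf Step 2: the invariant.}
For $\bv\in\Um_{n+1}(A)$, let $\wt(\bv)\in\overline K_1(A)$ be the Whitehead torsion of the Koszul complex of $\bv$. If $\bv\bw^t=1$, this is the class of the isomorphism $\iota_\bv+(\bw\wedge-)$ from the odd to the even part of $\bigwedge A^{n+1}$. In a suitable ordering of the standard bases, its matrix is the Suslin matrix of $(\bv,\bw)$.

If $\alpha\in\SL_{n+1}(A)$, the exterior powers of $\alpha$ identify the Koszul complexes of $e_1\alpha$ and $e_1$. So, with a fixed sign,
\[
\wt(e_1\alpha)=\pm\sum_j(-1)^j[\textstyle\bigwedge^j\alpha].
\]
This depends only on $[\alpha]\in K_1(A)$. Indeed, the homomorphisms
\[
\GL_r(A)\to K_1(A)[[s]],\qquad\alpha\mapsto(1+s)^{-r}\sum_j[\textstyle\bigwedge^j\alpha]s^j,
\]
are compatible with stabilization, so they factor through $K_1(A)$.

The Koszul complex of $(1+cz,x_1,\dots,x_{n-1},x_n^e)$ is the cone of multiplication by $1+cz$ on a resolution of $A/(x_1,\dots,x_{n-1},x_n^e)$. Filtering this module by the powers of $x_n$ gives, again with a fixed sign,
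\begin{equation}\label{wt}
\wt(1+cz,x_1,\dots,x_{n-1},x_n^e)=\pm e\,\kappa(c).
\end{equation}
By \cite[Proposition 2.2 and Corollary 2.5]{Su3}, the Suslin matrix of a row $(v_0,\dots,v_n)$ has the same class in $K_1$ as a matrix in $\SL_{n+1}$ with first row $(v_0,\dots,v_{n-1},v_n^{n!})$. So for each $c\in k$ there is $\beta_c\in\SL_{n+1}(A)$ with class $\pm\kappa(c)$ and first row $(1+cz,x_1,\dots,x_n^{n!})$.

Suppose that $(1+z,x_1,\dots,x_n)=e_1\alpha$ with $\alpha\in\SL_{n+1}(A)$. By Step 1, $[\alpha]=[\beta_c]$ in $\overline K_1(A)$ for some $c$. Both determinants are $1$, so the equality holds in $K_1(A)$. Then \eqref{wt} gives
\[
\pm\kappa(1)=\wt(e_1\alpha)=\wt(e_1\beta_c)=\pm\kappa(n!\,c)=0,
\]
which is a contradiction.
\end{proof}

For the second case we use Euler classes \cite{Fa,BW}. Let $X$ be smooth of dimension $n$ over a field $F$ of characteristic zero. A vector bundle $\mathcal P$ of rank $n$ with an isomorphism $\det\mathcal P^\vee\cong\omega_X$ has an Euler class in the Witt cohomology group $H^n(X,\mathbf W(\omega_X))$. This class is zero if $\mathcal P$ has a nowhere vanishing section. If a section has only simple $F$-rational zeros, the class is the sum over these zeros of the rank one forms given by the Jacobian determinants. If $X$ is projective, the transfers from the closed points define a degree map $H^n(X,\mathbf W(\omega_X))\to W(F)$.

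\begin{proof}[Proof in case {\rm(2)}]
Let $O$ be the completion of the discrete valuation ring $\Z[a_1,\dots,a_n]_{(2)}$, and let $F$ be its fraction field. Put
\[
\widetilde A=O[z,x_1,\dots,x_n]/(z^2-\textstyle\sum a_ix_i^2-4),
\]
so that $\widetilde A/2\widetilde A=A$. The row $(1+z,x_1,\dots,x_n)$ is unimodular over $\widetilde A$, since $1-z^2\equiv-3$ modulo the $x_i$. Let $\mathcal P$ be its kernel.

Suppose that the row is completable over $A$. Lifting a basis shows that $\mathcal P_g$ is free for some $g\in1+2\widetilde A$. Let $X=\Spec\widetilde A_g[1/2]$. It is open in the smooth projective quadric $\overline X$ over $F$ given by $z^2-\sum a_ix_i^2=4w^2$.

Let $\phi=\bigotimes_i\langle1,-a_i\rangle$. We claim that $\phi$ is hyperbolic over the residue field $L$ of every closed point of $\overline X\setminus X$. As $\phi$ is a Pfister form, it suffices to show that its subform $z^2-\sum a_ix_i^2$ is isotropic over $L$. This is clear if $w=0$. Otherwise we may take $w=1$, and $g$ vanishes at the point. Then the coordinates are not all integral over $O$, so some $x_j$ is not integral. By Hensel's lemma, $1+4/(a_jx_j^2)=c^2$ for some $c\in L^\times$. Replacing $x_j$ by $cx_j$ gives an isotropic vector.

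By the claim and the projection formula, the map $\phi\cdot\deg$ factors through the quotient $H^n(X,\mathbf W(\omega_X))$ of $H^n(\overline X,\mathbf W(\omega_{\overline X}))$. We evaluate it on the Euler class of $\mathcal P$, which is zero on $X$, by using the section
\[
(0,x_2,-x_1,\dots,x_n,-x_{n-1}).
\]
Its zeros are the points $x=0$, $z=\pm2$, and both lie in $X$. Let $\epsilon_0,\dots,\epsilon_n$ be the standard basis of $\widetilde A^{n+1}$. Near the two zeros, $\mathcal P$ has the basis $b_i=\epsilon_i-x_i(1+z)^{-1}\epsilon_0$, $1\le i\le n$. In this basis the section has Jacobian determinant $1$ with respect to $x_1,\dots,x_n$. The elements $(1+z)\,b_1\wedge\dots\wedge b_n$ and $z^{-1}dx_1\wedge\dots\wedge dx_n$ extend to generators of $\det\mathcal P$ and $\omega_X$. With respect to these generators the Jacobian determinant is $z/(1+z)$, which takes the values $2/3$ and $2$. Hence $\phi\otimes\langle2/3,2\rangle=0$ in $W(F)$. In particular, $\phi\otimes\langle1,3\rangle$ is isotropic.

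The form $\langle1,3\rangle$ is isometric to $u^2+uv+v^2$. Reducing a primitive zero modulo $2$ and clearing denominators, we obtain a relation
\[
\sum_{\Gamma\subset\{1,\dots,n\}}\Big(\prod_{i\in\Gamma}a_i\Big)(u_\Gamma^2+u_\Gamma v_\Gamma+v_\Gamma^2)=0
\]
in $\F_2[a_1,\dots,a_n]$, where the $u_\Gamma,v_\Gamma$ are not all zero. Fix a monomial order. If $(u,v)\ne(0,0)$, then $u^2+uv+v^2$ is nonzero and its leading monomial is a square. So the nonzero summands have distinct leading monomials, which is a contradiction.
\end{proof}

\subsection{Questions}
Two problems are left open by our arguments. The first concerns the size of the examples.

\begin{question}
Let $p\le n$ be a prime. What is the least dimension of a Noetherian local $\F_p$-algebra $R$ for which some row in $\Um_{n+1}(R[t])$ is not completable?
\end{question}

By \cite{Su2} and Theorem \ref{sharp}, the answer lies between $n$ and $2n$, and it equals $n$ when $p=2$ and $n$ is even. Our examples are singular, so they do not bear on the remaining case of the Bass--Quillen conjecture.

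\begin{question}
Let $R$ be a ramified regular local ring of dimension $d$ and residue characteristic $p$. Are the rows in $\Um_{n+1}(R[t])$ completable for $p\le n\le d$?
\end{question}

\end{document}
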